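\documentclass[a4paper,oneside,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\e}{\mathrm e}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Hp}{\mathbb H}
\newcommand{\D}{\mathcal D}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Boundaries of Bers and Maskit slices]{Hausdorff dimension of the boundaries of Bers and Maskit slices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Bers and Maskit embeddings realise the Teichm\"uller space of the once-punctured torus as a plane domain whose boundary looks fractal in computer pictures. We prove that it is: every arc of the boundary has Hausdorff dimension at least $1+\gamma$, where $\gamma>0$ does not depend on the slice. Consequently, the boundary of quasi-Fuchsian space has dimension greater than three. We also show that the boundary of each slice twists at almost every point, and that its harmonic measure is singular to length. The proof treats the boundary as a conjugacy between the Gauss map and the action of the mapping class group on traces, and compares the two rates of expansion.
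\end{abstract}

\maketitle

\section{Introduction and statement of results}

This paper is about the size of the boundary of the Teichm\"uller space of the once-punctured torus. We identify this space with the upper half-plane $\Hp$, put $\overline\Hp:=\Hp\cup\R\cup\{\infty\}$, and label the non-peripheral simple closed curves on the torus by their slopes $s\in\Q\cup\{\infty\}$. A \emph{punctured torus group} is a discrete faithful representation of the fundamental group into $\mathrm{PSL}_2(\C)$ for which the loop around the puncture is parabolic. It has a pair of end invariants $(\tau,\sigma)$ in
\[
\mathcal E:=(\overline\Hp\times\overline\Hp)\setminus\{(\zeta,\zeta):\zeta\in\R\cup\{\infty\}\},
\]
and it is quasi-Fuchsian precisely when $\tau,\sigma\in\Hp$. We rely on Minsky's classification \cite[Theorems A and B]{Minsky}: \emph{each pair in $\mathcal E$ belongs to exactly one conjugacy class of punctured torus groups, and this class depends continuously on the pair.}

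Lift the groups continuously to $\mathrm{SL}_2(\C)$, so that simple curves have positive trace when $\tau=\sigma$. Let $t_s(\tau,\sigma)$ be the trace of the curve of slope $s$. It is never zero, since the groups are torsion free. If $r,s,u$ and $r,s,u'$ are adjacent Farey triangles, then (see e.g.\ \cite{Bowditch})
\begin{equation}\label{markov}
t_r^2+t_s^2+t_u^2=t_rt_st_u\quad\text{and}\quad t_u+t_{u'}=t_rt_s .
\end{equation}
A change of marking $g\in\mathrm{PSL}_2(\Z)$ gives $t_{gs}(g\tau,g\sigma)=t_s(\tau,\sigma)$. For $g$ of determinant $-1$, acting anticonformally on $\Hp$, the same holds after complex conjugation. The triple $T:=(t_0,t_\infty,t_1)$ determines the group, so $T:\mathcal E\to\C^3$ is continuous and injective.

Now fix $\sigma$. For $\sigma\in\Hp$, the \emph{Bers embedding} $\phi=\phi_\sigma$ sends $\tau$ to the Schwarzian derivative of the projective structure which the group induces on the end $\sigma$. This is an element of a one-dimensional vector space, which we identify with $\C$ (see \cite{Bers}). For $\sigma=\infty$, the \emph{Maskit embedding} is $\phi:=t_0(\cdot,\infty)$. In both cases the domain $\phi(\Hp)$ is called a \emph{slice}, and the following hold.
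\begin{itemize}
\item[(S1)] $\phi$ is holomorphic on $\Hp$, and extends continuously and injectively to $\overline\Hp$, with the exception of the point $\sigma$ in the Maskit case.
\item[(S2)] For each slope $s$ there is an entire function $P_s$ with $t_s(\cdot,\sigma)=P_s\circ\phi$.
\end{itemize}
Property (S1) comes from Minsky's theorem. For Bers slices, (S2) expresses that the monodromy of a linear differential equation is entire in its coefficient. For the Maskit slice, see Example~1 in Section~\ref{sec:examples}.

We will analyse the boundary curve $\phi(\R)$ through the sets
\begin{align*}
\D_\infty&:=\{\zeta\in\R:|\phi'(\zeta+iy)|\to\infty\text{ as }y\searrow0\},\\
\D_0&:=\{\zeta\in\R:|\phi'(\zeta+iy)|\to0\text{ as }y\searrow0\},\\
\D_\sim&:=\{\zeta\in\R:\liminf_{y\searrow0}|\phi'(\zeta+iy)|=0,\ \limsup_{y\searrow0}|\phi'(\zeta+iy)|=\infty\}.
\end{align*}
Our main result is the following.

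\begin{thm}\label{main}
There is a constant $\gamma>0$ such that, for the Maskit embedding and for every Bers embedding $\phi$, and for every open interval $J\subset\R$,
\[
\dim_H\phi(J)\ge\dim_H\phi(J\cap\D_\infty)\ge1+\gamma .
\]
\end{thm}

The second theorem describes the typical boundary point. Recall that $\phi(\zeta)$ is a \emph{twist point} if $\arg(w-\phi(\zeta))$ is unbounded above and below along every path in the slice ending at $\phi(\zeta)$. Put $L(y):=(\log y^{-1}\cdot\log\log\log y^{-1})^{1/2}$.

\begin{thm}\label{twist}
Let $\phi$ be the Maskit embedding or a Bers embedding.
\begin{enumerate}
\item There is an absolute constant $c>0$ such that for Lebesgue almost every $\zeta$,
\[
\liminf_{y\searrow0}\frac{\log|\phi'(\zeta+iy)|}{L(y)}\le-c\quad\text{and}\quad\limsup_{y\searrow0}\frac{\log|\phi'(\zeta+iy)|}{L(y)}\ge c .
\]
In particular, $\D_\sim$ has full measure.
\item The null sets $\D_0$ and $\D_\infty$ both have Hausdorff dimension one.
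\item Harmonic measure of the slice is carried by twist points, and it is singular to one-dimensional Hausdorff measure.
\end{enumerate}
\end{thm}

The intricate shape of these curves has been known since Wright's computer pictures (see \cite{KeenSeries}, \cite{MSW}, and \cite{KSWY} for Bers slices). McMullen showed that cusps are dense in Bers boundaries \cite{Cusps}, and studied the scaling at points fixed by pseudo-Anosov classes \cite{McMullen}. Minsky \cite{Minsky} proved that the curves are simple. Miyachi \cite{Miyachi} proved that they are cusp-shaped at the rational points, and hence are not quasicircles. The closest earlier result known to us is Goodman's \cite{Goodman}, which gives an uncountable dense set of points about which the boundary spirals infinitely. All of this is compatible with rectifiability, and to our knowledge it was open whether the dimension exceeds one. The analogous question for the boundary of the Mandelbrot set was answered by Shishikura \cite{Shishikura}.

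Since $\gamma$ is the same for all slices, Theorem~\ref{main} also says something about the full deformation space. This is an open subset of the complex surface $x^2+y^2+z^2=xyz$.

\begin{cor}\label{QF}
The boundary of the quasi-Fuchsian space of the once-punctured torus has Hausdorff dimension at least $3+\gamma$.
\end{cor}

Our starting point is the work of Jordan, Kesseb\"ohmer, Pollicott and Stratmann \cite{JKPS} on conjugacies between expanding interval maps. There the logarithm of a difference quotient is governed by the Birkhoff sums of the difference of two potentials. Unless this difference is a coboundary, the sums oscillate for a measure of zero mean, by the law of the iterated logarithm. For slightly tilted measures they drift to infinity, and this yields the dimension estimates. In our setting the two systems are the Gauss map and the polynomial maps by which changes of marking act on traces. At the golden mean their multipliers are $(7+3\sqrt5)/2$ and $(5+\sqrt{21})/2$, and so they differ.

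The obstacle is that we have no H\"older potential and no bounded distortion for the second system, so that one periodic orbit says nothing a priori about the others. We get around this by following the radius of the largest disc about a point near the boundary on which the current traces stay under control. This disc is allowed to leave the slice. If $\log|\phi'|$ hardly moves, Beurling's estimate forces the radius to keep pace with the Teichm\"uller scale. A long block of ones in the continued fraction then makes the disc impossibly large.

Section~\ref{sec:main} contains the proof of Theorem~\ref{main}, and Section~\ref{sec:twist} that of Theorem~\ref{twist}. Two examples are given in Section~\ref{sec:examples}, and Corollary~\ref{QF} is proved in Section~\ref{sec:QF}.

\begin{rem}
(1) The passage from fluctuations of $\log|\phi'|$ to dimension greater than one has a long history. See Bowen \cite{Bowen}, Przytycki, Urba\'nski and Zdunik \cite{PUZ}, \cite{Zdunik}, Jones \cite{Jones}, and Bishop and Jones \cite{BJ}; for connected Julia sets see the recent work of Gao and Xu \cite{GX}. The martingale used below is Makarov's \cite{Makarov}. The main new step here is Proposition~\ref{key}.

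(2) For the dynamics of the trace maps and its relation to Bers slices, see \cite{McMullen} and \cite{Cantat}. The eigenvalue computation in Lemma~\ref{golden} is well known. We do not use any hyperbolicity of these maps.

(3) The constant $\gamma$ comes from compactness and is not explicit. We do not compute the dimension, and we do not prove that it is less than two or that it is the same for all slices.
\end{rem}

\section{Proof of Theorem \ref{main}}\label{sec:main}

We write $a\ll b$ if $a\le Cb$ for an absolute constant $C$, and $a\asymp b$ if $a\ll b\ll a$. Absolute constants do not depend on the slice.

\subsection{The geometry of the derivative of $\phi$}

Let $\zeta=[a_1,a_2,\dots]\in(0,1)$ be irrational, with convergents $p_n/q_n$, where $p_{-1}=q_0=1$ and $p_0=q_{-1}=0$. Put
\[
g_n(t):=\frac{p_n+p_{n-1}t}{q_n+q_{n-1}t}.
\]
This has determinant $(-1)^n$, and $g_n^{-1}\zeta=[a_{n+1},a_{n+2},\dots]$. The \emph{cylinder} $g_n((0,1))$ has length $1/(q_n(q_n+q_{n-1}))$. On $\overline\Hp$ we have
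\begin{equation}\label{bottom}
g_{n+1}^{-1}\sigma=1/\overline{g_n^{-1}\sigma}-a_{n+1}.
\end{equation}

Let $H:=\{\sigma\in\overline\Hp:\re\sigma\le-1\}\cup\{\infty\}$. Since $g_n^{-1}\sigma+q_n/q_{n-1}\to0$, equation \eqref{bottom} shows that $g_n^{-1}\sigma\in H$ for all large $n$. Hence every irrational number lies in arbitrarily short intervals $g((0,1))$ with $g\in\mathrm{PSL}_2(\Z)$ and $g^{-1}\sigma\in H$. Replacing $(\phi,\sigma)$ by $(\phi\circ g,g^{-1}\sigma)$ preserves (S1) and (S2), and transports the sets $\D_\infty,\D_0,\D_\sim$ by $g$. So from now on we work over $(0,1)$ and assume that $\sigma\in H$. By \eqref{bottom}, we then have $g_n^{-1}\sigma\in H$ for all $n\geq 0$.

We refine the cylinders to a binary tree of intervals with root $(0,1)$. Inside a cylinder, the next digit $a$ is revealed in stages. The interval $\{a\ge2^j\}$, beginning with $j=0$, is split into $\{2^j\le a<2^{j+1}\}$ and $\{a\ge2^{j+1}\}$. A finite block of digits is halved repeatedly until one digit remains. As $g_n$ has distortion at most $4$ on $[0,1]$, there is an absolute $c_0\in(0,1/2)$ such that each child has at least $c_0$ times the length of its parent.

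Let $I_k$ be the node of depth $k$ containing $\zeta$, and let $k(n)$ be the depth of the $n$-th cylinder. Then
\begin{equation}\label{tree}
c_0\le\frac{|I_{k+1}|}{|I_k|}\le\e^{-c_0},\qquad 1\le k(n)-k(n-1)\le1+2\log_2a_n,\qquad\frac{|I_{k(n+2)}|}{|I_{k(n)}|}\le\frac14 .
\end{equation}
For a node $I$, let $z_I$ be the point at height $|I|$ above its midpoint.

\begin{lem}\label{bloch}
There are real numbers $B(I)$ with $|B(I)-\log|\phi'(z_I)||\ll1$, such that $|I|B(I)=|I'|B(I')+|I''|B(I'')$ for the children $I',I''$ of $I$. Put $s(I):=|I|\e^{B(I)}$. Then
\[
|B(I')-B(I)|\ll1,\quad|\phi(z_{I'})-\phi(z_I)|\ll s(I),\quad s(I')\asymp s(I)\asymp\dist(\phi(z_I),\partial\phi(\Hp)).
\]
The image of the hyperbolic unit disc about $z_I$ contains a disc $W(I)$ with centre $\phi(z_I)$ and radius $\asymp s(I)$. The discs $W(I)$ have bounded overlap.
\end{lem}

\begin{proof}
Koebe's distortion theorem gives
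\[
|\log\phi'(x+iy)-\log\phi'(z_I)|\ll1+\log(|I|/y)\quad\text{for }x\in\overline I,\ 0<y\le|I| .
\]
So a primitive $F$ of $\log\phi'$ extends continuously to $\R$. For $I=(a,b)$, put $B(I):=\re(F(b)-F(a))/(b-a)$. Additivity is clear. Integrating along the three upper sides of the square over $I$ gives the comparison with $\log|\phi'(z_I)|$. The remaining estimates are Koebe's theorems. The overlap is bounded because $\phi$ is injective and, by \eqref{tree}, a hyperbolic disc of radius two contains boundedly many points $z_I$.
\end{proof}

We multiply $\phi$ by a constant so that $B((0,1))=0$. Along the branch of $\zeta$ we abbreviate
\[
z_k:=z_{I_k},\qquad s_k:=s(I_k),\qquad B_k:=B(I_k),\qquad\Delta_k:=B_k-B_{k-1}.
\]
The sequence $B_k$ takes the place of the Birkhoff sums in \cite{JKPS}.

Fix an absolute $\delta_0\in(0,1/2)$ such that $\delta_0|\Delta_k|\le1/2$ always. For $|\delta|\le\delta_0$, define a probability measure $\nu_\delta$ on $(0,1)$ by
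\begin{equation}\label{nu}
\nu_\delta(I_k):=|I_k|\prod_{j=1}^k(1+\delta\Delta_j)\le|I_k|\e^{\delta B_k}.
\end{equation}
This is consistent by Lemma~\ref{bloch}. Each child has conditional probability at least $c_0/2$, so $\nu_\delta$ has no atoms. Also, $\nu_0$ is Lebesgue measure.

We will use two standard facts. The first is the strong law for martingale differences with uniformly bounded second moments. The second is the maximal inequality: for a finite sequence $x_i\ge0$ and $\lambda>0$, at most $\lambda^{-1}\sum x_i$ indices are the right end of a block on which the average exceeds $\lambda$. The same holds for left ends.

Let $V_k$ be the conditional expectation of $\Delta_k^2$ given $I_{k-1}$, with respect to Lebesgue measure. Then $c_0\Delta_k^2\le V_k\ll1$. The conditional expectation of $\Delta_k$ with respect to $\nu_\delta$ is $\delta V_k$. Hence
\begin{equation}\label{drift}
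B_K=\delta\sum_{k\le K}V_k+o(K),\qquad\nu_\delta\text{-almost everywhere}.
\end{equation}
It remains to bound the size of the increments $\Delta_k$ from below, on average.

\subsection{The trace maps}

Define entire maps $X_n:\C\to\C^3$ by
\[
X_n:=(P_{g_n(0)},P_{g_n(\infty)},P_{g_n(1)}).
\]
Then $X_n(\phi(\tau))$ is equal to $T(g_n^{-1}\tau,g_n^{-1}\sigma)$ for even $n$, and to its complex conjugate for odd $n$. For $a\ge1$, define the polynomial map
\[
\Psi_a(x,y,z):=(y_a,x,y_{a+1}),\quad\text{where }y_0:=y,\ y_1:=z,\ y_{i+1}:=xy_i-y_{i-1}.
\]
By \eqref{markov} and the identity theorem, $X_{n+1}=\Psi_{a_{n+1}}\circ X_n$ on all of $\C$.

Put $U_n:=\{\tau\in\Hp\cup\R:|\tau-\zeta|\le q_n^{-2}/100\}$.

\begin{lem}\label{compact}
There is a compact set $\mathcal K\subset\{x^2+y^2+z^2=xyz\neq0\}$ containing $X_n(\phi(U_n))$ for all $n$, all $\zeta$ and all slices. For each $\theta>0$ there is $\theta'>0$, depending only on $\theta$, such that for $\tau,\tau'\in U_n$,
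\begin{align*}
q_n^2|\tau-\tau'|\le\theta'&\implies|X_n(\phi(\tau))-X_n(\phi(\tau'))|\le\theta,\\
q_n^2|\tau-\tau'|\ge\theta&\implies|X_n(\phi(\tau))-X_n(\phi(\tau'))|\ge\theta'.
\end{align*}
\end{lem}

\begin{proof}
We have $1/(2q_n)\le|q_{n-1}\zeta-p_{n-1}|\le1/q_n$. So, for $\tau,\tau'\in U_n$,
\[
\frac{|g_n^{-1}\tau-g_n^{-1}\tau'|}{|\tau-\tau'|}=\frac1{|q_{n-1}\tau-p_{n-1}|\,|q_{n-1}\tau'-p_{n-1}|}\in[q_n^2/2,\,5q_n^2].
\]
Therefore $(g_n^{-1}\tau,g_n^{-1}\sigma)$ lies in the compact subset $\{\dist(\cdot,[0,1])\le1/4\}\times H$ of $\mathcal E$. On this set $T$ is continuous and injective, and hence $T$ and its inverse are uniformly continuous.
\end{proof}

The next lemma says that a large digit costs only a power of its size.

\begin{lem}\label{lip}
There is an absolute $C_0\ge1$ such that, with $\Lambda(a):=C_0a^3$, the following holds. If $X$ and $\Psi_a(X)$ both lie in $\mathcal K$, and $Y\in\C^3$ satisfies $|Y-X|\le1/\Lambda(a)$, then
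\[
|\Psi_a(Y)-\Psi_a(X)|\le\Lambda(a)|Y-X| .
\]
\end{lem}

\begin{proof}
Let $X=(x,y,z)$, and write $x=\xi+\xi^{-1}$ with $|\xi|\ge1$. The numbers $\alpha_i:=y_{i+1}-\xi^{-1}y_i$ satisfy $\alpha_{i+1}=\xi\alpha_i$. The equation $x^2+y^2+z^2=xyz$ reads $\alpha_0(z-\xi y)=-x^2$. Since $X\in\mathcal K$, this gives $|\alpha_0|\gg1$. Since $\Psi_a(X)\in\mathcal K$, we have $|\alpha_a|\ll1$. Thus $|\xi|^a\ll1$.

Let $M(x)$ be the matrix taking $(y_{i-1},y_i)$ to $(y_i,y_{i+1})$. Up to sign, the entries of $M(x)^i$ are of the form $\xi^{j-1}+\xi^{j-3}+\dots+\xi^{1-j}$ with $0\le j\le i+1$. So $\|M(x)^i\|\le Ca$ for $0\le i\le a$, with $C$ absolute. Expanding the product, we find for $|x'-x|\le a^{-2}$ that
\[
\|M(x')^a-M(x)^a\|\le\sum_{j\ge1}\binom aj|x'-x|^j(Ca)^{j+1}\ll a^3|x'-x| .
\]
The lemma follows.
\end{proof}

Put $\omega_\pm:=(-1\pm\sqrt5)/2$ and $X_*:=T(\omega_+,\omega_-)$. Note that $\omega_+=[1,1,\dots]$.

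\begin{lem}\label{golden}
The point $X_*$ is fixed by $\Psi_1^2$. There are a norm on $\C^3$ and a ball about $X_*$ on which $\Psi_1^2$ is Lipschitz with constant $5$.
\end{lem}

\begin{proof}
The change of marking $g_2$ with digits $1,1$ fixes both $\omega_\pm$. So $X_*$ is fixed by
\[
\Psi_1^2(x,y,z)=(xz-y,\ z,\ xz^2-yz-x).
\]
The fixed point equations give $y=z$ and $x+y=xy$. Together with $x^2+2y^2=xy^2$ and $y\ne0$, they give $y^2-3y+3=0$ and $x+y=xy=3$. The derivative at $X_*$ is
\[
\begin{pmatrix}y&-1&x\\0&0&1\\y^2-1&-y&6-y\end{pmatrix},
\]
with characteristic polynomial $(\lambda-1)(\lambda^2-5\lambda+1)$. Its spectral radius is $(5+\sqrt{21})/2$, which is less than $5$.
\end{proof}

We also need some statistics of the digits. For $A\ge1$ and even $n$, put
\[
f_n:=2\sum_{i\in\{n+1,n+2\},\ a_i>A}\log\Lambda(a_i).
\]
Call an even $n$ \emph{calm} if $f_{n-2}+f_{n-4}+\dots+f_{n-2j}\le j/6$ for all $1\le j\le n/2$. This property depends only on $a_1,\dots,a_n$.

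\begin{lem}\label{digits}
There are absolute constants $A$ and $C_1$ such that the following hold for $|\delta|\le\delta_0$ and $\nu_\delta$-almost every $\zeta$.
\begin{enumerate}
\item We have $k(n)\le C_1n$ for all large $n$.
\item For every even $M\geq 2$, the calm $n$ with $a_{n+1}=\dots=a_{n+M}=1$ have lower density at least $(c_0/2)^M/4$ in the integers.
\end{enumerate}
\end{lem}

\begin{proof}
Given $a_1,\dots,a_n$, the probability that $a_{n+1}\ge2^j$ is at most $(1-c_0/2)^j$, and the probability that $a_{n+1}=1$ is at least $c_0/2$. So $\log a_{n+1}$ has uniformly bounded conditional second moments. Part (1) follows from \eqref{tree} and the strong law.

For $A$ large, the conditional expectation of $f_n$ is at most $1/12$. By the strong law and the maximal inequality, the calm integers then have lower density at least $1/2$ among the even integers. Each is followed by $M$ ones with conditional probability at least $(c_0/2)^M$. Part (2) follows by applying the strong law in each residue class modulo $M$.
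\end{proof}

\subsection{The oscillation of the derivative}

The following proposition replaces the cohomological independence assumed in \cite{JKPS}.

\begin{prop}\label{key}
There is an absolute $\epsilon>0$ such that for $|\delta|\le\delta_0$ and $\nu_\delta$-almost every $\zeta$,
\[
\sum_{k\le K}|\Delta_k|>\epsilon K\quad\text{for all large }K .
\]
\end{prop}

Fix $\zeta$ as in Lemma~\ref{digits}, and let $K$ be large. Put
\[
N:=\lfloor K/(2C_1)\rfloor\quad\text{and}\quad w_*:=\phi(z_K).
\]
Then $k(N)\le K/2$, so that
\begin{equation}\label{deep}
q_n^2|z_K-\zeta|\le2\e^{-c_0K/2}\quad\text{for all }n\le N .
\end{equation}
In particular, $X_n(w_*)\in\mathcal K$ for these $n$.

Let $r_n$ be the largest radius such that $|X_n-X_n(w_*)|\le1$ on the disc $D(w_*,r_n)$. It is finite, since $X_n$ is entire and not constant. By the Schwarz lemma,
\begin{equation}\label{schwarz}
|X_n(w)-X_n(w_*)|\le|w-w_*|/r_n\quad\text{for }w\in D(w_*,r_n).
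\end{equation}
We compare $r_n$ with the size of the slice at the same level by means of
\[
d_n:=\log(s_{k(n)}/r_n).
\]
Call $k\le K$ \emph{good} if $\sum_{k<j\le k'}|\Delta_j|\le c_0(k'-k)/2$ for all $k<k'\le K$. For good $k$, \eqref{tree} gives $s_{k'}\le\e^{-c_0(k'-k)/2}s_k$ for $k\le k'\le K$. Summing the steps in Lemma~\ref{bloch}, we obtain
\begin{equation}\label{good}
|\phi(z_k)-w_*|\ll s_k .
\end{equation}

\begin{lem}\label{radius}
There are absolute constants $D$, $C_2$ and an absolute even integer $m_0$ such that the following hold for large $K$, provided that all indices of $r$ and of the digits are at most $N$.
\begin{enumerate}
\item We have $r_{n+1}\ge r_n/\Lambda(a_{n+1})$.
\item If $d_n>D$ and $a_{n+1},a_{n+2}\le A$, then $r_{n+2}\ge r_n/2$.
\item If $k(n)$ is good, then $d_n\ge-C_2$.
\item If $n$ is even and $a_{n+1}=\dots=a_{n+2m+2m_0}=1$, then $r_{n+m_0+2m}\gg5^{-m}r_n$.
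\end{enumerate}
\end{lem}

\begin{proof}
(1) This follows from \eqref{schwarz} and Lemma~\ref{lip}.

(2) We use the following consequence of Beurling's projection theorem (see \cite[Chapter III]{GM}), applied to the subharmonic function $\log|F|$. There is an absolute $\alpha>0$ with this property: if a holomorphic map $F$ satisfies $|F|\le1$ on a disc, and $|F|\le\theta<1$ on a curve from the centre to the boundary circle, then $|F|\le\theta^\alpha$ on the concentric disc of half the radius.

Choose $\theta$ with $\theta^\alpha=\Lambda(A)^{-2}/2$. By Lemma~\ref{compact} and \eqref{tree}, there is an absolute $j$ such that, with $k:=k(n)+j$, the map $X_n\circ\phi$ varies by at most $\theta$ on the half-disc $\{|\tau-\zeta|\le2|I_k|\}$. This half-disc contains the segment $[z_K,z_k]$. For large $K$, the point $z_K$ lies outside the hyperbolic unit disc about $z_k$, so $w_*\notin W(I_k)$. Hence
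\[
|\phi(z_k)-w_*|\gg s_k\gg s_{k(n)}=\e^{d_n}r_n .
\]
If $D$ is large enough, the curve $\phi([z_K,z_k])$ therefore runs from $w_*$ to the outside of $D(w_*,r_n)$. It follows that $|X_n-X_n(w_*)|\le\Lambda(A)^{-2}$ on $D(w_*,r_n/2)$. Two applications of Lemma~\ref{lip} give the claim.

(3) Let $\tau_1:=\zeta+iq_n^{-2}/100$ and $\tau_2:=\zeta+iq_n^{-2}/200$. These points are at bounded hyperbolic distance from $z_{k(n)}$. By Koebe's theorem and \eqref{good}, both $\phi(\tau_i)$ lie in a disc $D(w_*,R)$ with $R\ll s_{k(n)}$. By Lemma~\ref{compact}, the values of $X_n$ at these two points differ by $\gg1$. So \eqref{schwarz} gives $r_n\ll R$.

(4) Let $j$ be even with $n+m_0\le j\le n+m_0+2m$. The $m_0$ digits on either side of level $j$ are ones. Hence $g_j^{-1}\zeta$ is close to $\omega_+$ if $m_0$ is large. By \eqref{deep} and the estimate in the proof of Lemma~\ref{compact}, so is $g_j^{-1}z_K$. The iterates of $\sigma\mapsto1/\overline\sigma-1$ converge to $\omega_-$ uniformly on $H$, so $g_j^{-1}\sigma$ is close to $\omega_-$, by \eqref{bottom}. Since $T$ is continuous, we can fix $m_0$ so that all the points $X_j(w_*)$ lie in the ball of Lemma~\ref{golden} shrunk by a factor two.

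Now let $|w-w_*|\le c\,5^{-m}r_{n+m_0}$, for a small absolute $c$. Starting from \eqref{schwarz}, induction on $i\le m$ shows that $X_{n+m_0+2i}(w)$ lies in the ball of Lemma~\ref{golden}, at distance $\ll c\,5^{i-m}$ from $X_{n+m_0+2i}(w_*)$. Thus $r_{n+m_0+2m}\gg5^{-m}r_{n+m_0}$. Finally, $r_{n+m_0}\gg r_n$ by (1).
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
Suppose that $\sum_{k\le K}|\Delta_k|\le\epsilon K$ for some large $K$, where $\epsilon$ will be chosen below. For even $n\le N-2$, put
\[
e_n:=\sum_{k(n)<k\le k(n+2)}|\Delta_k|,\quad\text{so that}\quad\sum_ne_n\le\epsilon K .
\]

\emph{The disc keeps pace with the slice.} By \eqref{tree},
\[
d_{n+2}\le d_n-\log4+e_n+\log(r_n/r_{n+2}).
\]
We bound the last term by Lemma~\ref{radius}. If one of $a_{n+1},a_{n+2}$ exceeds $A$, it is at most $f_n$. Otherwise it is at most $2\log\Lambda(A)$, and it is at most $\log2$ if also $d_n>D$. With $D':=D+2\log\Lambda(A)$, we obtain in all cases
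\begin{equation}\label{queue}
d_{n+2}\le\max\{d_n-\log2,\ D'\}+e_n+f_n .
\end{equation}
Suppose that $n$ is calm and that
\begin{equation}\label{quiet}
e_{n-2}+e_{n-4}+\dots+e_{n-2j}\le j/6\quad\text{for all }1\le j\le n/2 .
\end{equation}
Iterating \eqref{queue} then gives $d_n\le\max\{D'+1,\ d_0-n/6\}$. The point $w_*$ lies in a compact set independent of $K$, and $X_0$ is entire, so $d_0$ is bounded above independently of $K$. Hence
\begin{equation}\label{bounded}
d_n\le D'+1
\end{equation}
for all such $n\ge n_1$, where $n_1$ depends only on $\phi$.

\emph{A block of ones makes the disc too large.} Let $m\ge1$, and put $M:=2m+2m_0$ and $n':=n+m_0+2m$. Suppose that $n\le N-M$ satisfies \eqref{bounded}, that it is followed by $M$ ones, and that
\begin{equation}\label{block}
e_n+e_{n+2}+\dots+e_{n+M-2}\le1\quad\text{and}\quad k(n')\text{ is good}.
\end{equation}
Since $((1+\sqrt5)/2)^4>6$, we have $q_{n'}^2\gg6^mq_n^2$. Together with \eqref{block}, this gives $s_{k(n')}\ll6^{-m}s_{k(n)}$. By parts (3) and (4) of Lemma~\ref{radius},
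\[
-C_2\le d_{n'}\le D'+C_3-m\log(6/5),
\]
with $C_3$ absolute. We fix an absolute $m$ for which this is impossible.

\emph{Counting.} Put $b:=(c_0/2)^M/5$. By Lemma~\ref{digits}, for large $K$ at least $bN$ calm integers in $[n_1,N-M]$ are followed by $M$ ones. Each of them must violate \eqref{quiet} or \eqref{block}. By the maximal inequality, at most $6\epsilon K$ integers violate \eqref{quiet}, and at most $2\epsilon K/c_0$ have $k(n')$ not good. At most $M\epsilon K$ violate the first condition in \eqref{block}. Therefore
\[
bN\le(6+2/c_0+M)\,\epsilon K .
\]
As $N=\lfloor K/(2C_1)\rfloor$, this is false for a sufficiently small absolute $\epsilon$.
\end{proof}

By the Cauchy--Schwarz inequality, Proposition~\ref{key} implies that $\nu_\delta$-almost everywhere
\begin{equation}\label{variance}
\sum_{k\le K}V_k\ge c_0\sum_{k\le K}\Delta_k^2\ge c_0\epsilon^2K\quad\text{for all large }K .
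\end{equation}

\subsection{The lower bound}

Let $\nu:=\nu_{\delta_0}$ and $\kappa:=\delta_0c_0\epsilon^2/2$. By \eqref{drift} and \eqref{variance}, there are $k_0$ and a Borel set $G$ of irrationals with $\nu(G)>0$, such that $B_k\ge\kappa k$ on $G$ for all $k\ge k_0$. In particular, $G\subset\D_\infty$. Put
\[
\gamma:=\frac{\kappa}{2\log(1/c_0)} .
\]
Let $I$ be a node of depth $k\ge k_0$ which meets $G$. Then $s(I)\ge|I|\ge c_0^k$, and \eqref{nu} gives
\begin{equation}\label{mass}
\nu(I)\le s(I)\,\e^{-(1-\delta_0)B(I)}\le s(I)\,\e^{-\kappa k/2}\le s(I)^{1+\gamma}.
\end{equation}

Let $w\in\phi([0,1])$. Take $r$ so small, independently of $w$, that $D(w,2r)$ contains no point $\phi(z_I)$ with $I$ of depth at most $k_0$. If $\zeta\in G$ and $\phi(\zeta)\in D(w,r)$, then $\phi(z_k)\to\phi(\zeta)$, so there is a first $k$ with $\phi(z_k)\in D(w,2r)$. Let $\mathcal I$ be the collection of the nodes $I_k$ arising in this way. It covers $G\cap\phi^{-1}(D(w,r))$.

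Let $I\in\mathcal I$. Since $w\in\partial\phi(\Hp)$, Lemma~\ref{bloch} gives $s(I)\ll r$. The point belonging to the parent of $I$ lies outside $D(w,2r)$. So every point of $W(I)$ is at distance $\ll s(I)$ from the circle $\partial D(w,2r)$. The discs $W(I)$ have bounded overlap, and a comparison of areas shows that the number of $I\in\mathcal I$ with $2^{-j-1}r<s(I)\le2^{-j}r$ is $\ll2^j$. Only $j\ge-j_0$ can occur, for an absolute $j_0$. By \eqref{mass},
\[
\nu\bigl(G\cap\phi^{-1}(D(w,r))\bigr)\le\sum_{I\in\mathcal I}s(I)^{1+\gamma}\ll\sum_{j\ge-j_0}2^j(2^{-j}r)^{1+\gamma}\ll r^{1+\gamma}.
\]
The mass distribution principle now gives $\dim_H\phi(G)\ge1+\gamma$. The interval $(0,1)$ could be placed inside any given interval $J$ by the initial change of marking. This proves Theorem~\ref{main}.\qed

\section{Proof of Theorem \ref{twist}}\label{sec:twist}

Countably many of the intervals $g((0,1))$ chosen at the start of Section~\ref{sec:main} cover the irrationals. The map $g$ sends a vertical ray to a geodesic asymptotic to a vertical ray. So, by Koebe's theorem, it suffices to work over $(0,1)$ as before. For $|I_{k+1}|\le y\le|I_k|$ we have
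\begin{equation}\label{ray}
\log|\phi'(\zeta+iy)|=B_k+O(1)\quad\text{and}\quad\log y^{-1}\asymp k\qquad(k\ge1).
\end{equation}

\emph{Oscillation.} For Lebesgue measure, $B_k$ is a martingale with bounded increments. By \eqref{variance}, its conditional variance $\mathcal V_K:=\sum_{k\le K}V_k$ satisfies $\mathcal V_K\asymp K$ for large $K$, almost everywhere. For such martingales, Stout's law of the iterated logarithm \cite{Stout} states that almost everywhere
\[
\limsup_{K\to\infty}\frac{\pm B_K}{\sqrt{2\mathcal V_K\log\log\mathcal V_K}}=1 .
\]
Together with \eqref{ray}, this gives (1).

\emph{Drift.} Let $0<\delta\le\delta_0$. By \eqref{drift}, \eqref{variance} and \eqref{ray}, we have $\nu_\delta(\D_\infty)=\nu_{-\delta}(\D_0)=1$. Since $|B_k|\ll k\ll\log(1/|I_k|)$, inequality \eqref{nu} gives $\nu_{\pm\delta}(I_k)\le|I_k|^{1-C\delta}$, with $C$ absolute. Any interval is covered, up to finitely many points, by boundedly many nodes of comparable length. So both sets have dimension at least $1-C\delta$. Letting $\delta$ tend to zero gives (2).

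\emph{Twisting.} McMillan's twist point theorem states that, at almost every $\zeta$, either a conformal map has a finite non-zero angular derivative or $\phi(\zeta)$ is a twist point. The first alternative is excluded by (1). By a theorem of Makarov, the restriction of harmonic measure to the twist points is singular to one-dimensional Hausdorff measure. Both theorems are in \cite[Chapter VI]{GM}. This gives (3).\qed

\section{Examples}\label{sec:examples}

\textbf{Example 1} (\emph{The Maskit slice}). For $\sigma=\infty$ the curve of slope $\infty$ is parabolic, so $t_\infty$ is constant and equal to $\pm2$. The first equation in \eqref{markov} becomes
\[
(t_1\mp t_0)^2=-4 .
\]
By continuity, $t_1$ is an affine function of $t_0$. The second equation then expresses every $t_s$ as a polynomial in $\phi=t_0$, which is (S2). Moreover, $\phi$ is injective because $T$ is. It is holomorphic on $\Hp$, being a locally uniform limit of the holomorphic functions $t_0(\cdot,\sigma)$ with $\sigma\in\Hp$. Up to an affine map, $\phi$ is the parameter $\mu$ of \cite{KeenSeries} and \cite{MSW}. So Theorem~\ref{main} applies to the curve drawn there.

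\medskip
\textbf{Example 2} (\emph{The golden mean}). The mismatch of multipliers can be seen at a single point. Let $\sigma\in H$ and $\zeta=\omega_+$, and let $\lambda>(5+\sqrt{21})/2$. Repeat the proof of Lemma~\ref{radius}(4) with $\phi(\zeta)$ in place of $w_*$ and $\lambda$ in place of $5$. It shows that $X_{2m}$ varies by at most one from its central value on a disc of radius $c\lambda^{-m}$ about $\phi(\zeta)$. The two test points in the proof of Lemma~\ref{radius}(3) then yield points $\tau_m\in\Hp$ with
\[
|\tau_m-\zeta|\asymp\Bigl(\frac{7+3\sqrt5}2\Bigr)^{-m}\quad\text{and}\quad|\phi(\tau_m)-\phi(\zeta)|\ge c'\lambda^{-m}.
\]
Here $c,c'>0$ depend on $\phi$ and $\lambda$. Hence $\phi$ is not H\"older continuous at $\zeta$ with any exponent larger than
\[
\frac{\log((5+\sqrt{21})/2)}{\log((7+3\sqrt5)/2)}=0.81\ldots
\]

\section{Proof of Corollary \ref{QF}}\label{sec:QF}

Let $\mathcal P$ be the complex surface of marked projective structures on the once-punctured torus whose Schwarzian derivative, relative to the Fuchsian structure, is integrable. It fibres over Teichm\"uller space, and the fibre over $\sigma$ is the complex line containing the Bers slice $\phi_\sigma(\Hp)$. The traces of the holonomy define a holomorphic map $h$ from $\mathcal P$ to the surface $x^2+y^2+z^2=xyz$ (see \cite{Hejhal}, \cite{KSWY}). Its image avoids the singular point $(0,0,0)$, since the holonomy is non-elementary.

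The union of the Bers slices is open in $\mathcal P$, and $h$ maps it bijectively onto quasi-Fuchsian space. So the Jacobian of $h$ does not vanish there. Consequently, its zeros are isolated in each fibre. Let $Y$ be the union of the curves $\phi_\sigma(\R)$, $\sigma\in\Hp$, with these zeros removed. By Theorem~\ref{main}, $Y$ meets every fibre in a set of dimension at least $1+\gamma$.

The base has real dimension two. The slicing inequality \cite[2.10.25]{Federer} states that, for a Lipschitz map to the plane, almost all fibres of a set of zero $(2+t)$-dimensional Hausdorff measure have zero $t$-dimensional measure. Applied in local trivialisations, it gives $\dim_HY\ge3+\gamma$.

Near each point of $Y$ the map $h$ is a diffeomorphism, so $\dim_Hh(Y)\ge3+\gamma$. Finally, $h(Y)$ consists of points $T(\zeta,\sigma)$ with $\zeta\in\R$ and $\sigma\in\Hp$. These are limits of quasi-Fuchsian groups and are not quasi-Fuchsian themselves, so they lie on the boundary.\qed

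\end{document}
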